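\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}

\newcommand*{\E}{\mathbb{E}}
\newcommand*{\ee}{\mathrm{e}}
\newcommand*{\one}{\mathbf{1}}
\newcommand*{\DD}{\mathbb{D}}
\newcommand*{\xh}{\widehat{x}}

\newtheorem{theorem}{Theorem}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Growth Rates in the Erd\H{o}s Discrepancy Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s conjectured, and Tao proved, that the sums $x_d+x_{2d}+\dots+x_{kd}$ of an infinite $\pm1$ sequence are unbounded. How fast they must grow remains open. We show that every $\pm1$ sequence of length $N$ has discrepancy at least of order $\log\log N/(\log\log\log N)^2$, and that every multiplicative one has discrepancy at least $(\log N)^c$ for an absolute constant $c>0$. The latter bound is best possible apart from the value of $c$. For unit vectors in a Hilbert space we obtain the lower bound $\sqrt{\log\log N}$. In the opposite direction, assuming that primes of both classes modulo $3$ occur in all intervals $(x,x+x^{\eta}]$, for every $\eta>0$ and large $x$, we construct a $\pm1$ sequence whose discrepancy is $o(\log N)$. Under this hypothesis the logarithmic growth predicted by Erd\H{o}s is false.
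\end{abstract}

\section{Introduction}

Discrepancy theory asks how evenly a two-colouring can split every member of a family of sets. For the family of all arithmetic progressions in $\{1,\dots,N\}$ the least possible imbalance has order $N^{1/4}$ \cite{Roth,MS}. For the homogeneous progressions $d,2d,\dots,kd$ it is far smaller, and its order is not known.

Erd\H{o}s \cite{Erdos} conjectured that it tends to infinity. Using SAT solvers, Konev and Lisitsa \cite{KL} proved that the longest $\pm1$ sequence of discrepancy $2$ has $1160$ terms. They also proved that the longest multiplicative sequence of discrepancy $3$ has $127\,645$ terms; for the completely multiplicative case see also \cite{LGS}. Tao \cite{Tao} then proved the conjecture in full, even for unit vectors in a Hilbert space.

The remaining question is quantitative. There are completely multiplicative sequences of discrepancy $O(\log N)$ \cite{BCC}, and Erd\H{o}s suggested that no $\pm1$ sequence does better \cite{EG}. Logarithmic growth along a subsequence is known for characters modified at finitely many primes \cite{KMPT}. The best general lower bound we know of is McNamara's \cite{McN}, who found a sum of size $(\log\log x)^{1/484-o(1)}$ with $k\le x$ and $d\le e^x$. In terms of the length $N$, this gives $(\log\log\log N)^{1/484-o(1)}$ for unrestricted sequences and $(\log\log N)^{1/484-o(1)}$ for completely multiplicative ones.

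In this article we improve these bounds to
\[
 \frac{c\log\log N}{(\log\log\log N)^2}\qquad\text{and}\qquad(\log N)^c
\]
respectively (Theorems~\ref{th:signs} and~\ref{th:mult}). The second bound holds for all multiplicative sequences. Thus a sequence of discrepancy $C\ge2$ has at most $\exp\exp(O(C\log^2C))$ terms, and a multiplicative one has at most $\exp(C^{O(1)})$ terms. These results are unconditional. We also show that Erd\H{o}s's logarithmic prediction contradicts a standard conjecture on primes in short intervals (Theorem~\ref{th:upper}).

Our main tool is an inequality of the type proved by Pilatte \cite{Pilatte}, who built on work of Helfgott and Radziwi\l\l\ \cite{HR}; see also \cite{TT,OpenAI}. The inequality is essentially theirs, as is the use of traces on a divisibility graph. We give a short proof of the version we need, by symmetrisation. Its treatment of random signs is in the spirit of \cite{BL,MOP}, and a comparison with independent residues is made, by other means, in \cite{OpenAI}. Averaging over a box of dilations comes from the Polymath5 reduction used in \cite{Tao}. Riesz products were applied to discrepancy by Hal\'asz \cite{Halasz}, and our use of the Chinese remainder theorem is a form of the rotation trick of \cite{KMPT}.

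Section~\ref{sec:prelim} contains definitions and tools. Section~\ref{sec:encoding} turns small discrepancy into constraints on local Fourier coefficients. The main theorems are proved in Section~\ref{sec:results}, and Section~\ref{sec:concl} records what is left open. Three technical proofs are placed in an appendix.

\section{Preliminaries}\label{sec:prelim}

We first fix terminology, then list the published results that we use, and finally state two estimates for averages over primes. We write $\ee(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from a real $\theta$ to the nearest integer. The letter $p$ denotes a prime, $\omega(q)$ is the number of distinct prime factors of $q$, and $\sum^*_a$ runs over the reduced residues modulo $q$. Throughout, $N$ is sufficiently large.

\subsection{Discrepancy of Sequences}

Let $x_1,\dots,x_N$ be unit vectors in a real Hilbert space, for instance signs. Their \emph{discrepancy} is
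\[
 \max_{kd\le N}\|x_d+x_{2d}+\dots+x_{kd}\|.
\]
A $\pm1$ sequence is \emph{multiplicative} if $x_{mn}=x_mx_n$ for coprime $m,n$, and \emph{completely multiplicative} if this holds for all $m,n$. In the latter case the discrepancy is the largest absolute value of a partial sum.

\begin{example}\label{ex:bcc}
Let $\chi_3$ be the non-principal character modulo $3$, and let $b(3^km)=\chi_3(m)$ for $3\nmid m$. Then $b$ is completely multiplicative, and
\[
 S_b(x)=\sum_{n\le x}b(n)=\sum_{k\ge0}\ \sum_{m\le x/3^k}\chi_3(m).
\]
Each inner sum is $0$ or $1$, so the discrepancy is at most $\log_3N+1$ \cite{BCC}. Multiplying the terms with different $k$ by orthonormal vectors gives discrepancy $O(\sqrt{\log N})$ \cite{Tao}.
\end{example}

\subsection{Results from Analytic Number Theory}

For multiplicative $f,g$ bounded by $1$, put
\[
 \DD(f,g;x)^2=\sum_{p\le x}\frac{1-\operatorname{Re}f(p)\overline{g(p)}}p .
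\]
This distance satisfies $\DD(f_1f_2,g_1g_2;x)\le\DD(f_1,g_1;x)+\DD(f_2,g_2;x)$ \cite{GS}. The first three facts below are classical; see \cite{IK}.

\begin{enumerate}
\item[(F1)] (Siegel--Walfisz, Vinogradov.) The primes up to $x$ are equidistributed among the reduced classes to each modulus $r\le\log^2x$, with relative error $O(1/\log x)$. If $2\le Z\le\log x$, then $\sum_{p\le x}\ee(p\theta)\ll\pi(x)/Z$ unless $\theta$ is within $Z^2/x$ of a fraction with denominator at most $Z^2$.

\item[(F2)] (Large sieve.) If $\Theta$ is $\delta$-separated modulo $1$ and $I$ is an interval of integers, then
\[
 \sum_{\theta\in\Theta}\Big\|\sum_{m\in I}y_m\ee(-m\theta)\Big\|^2\le(|I|+\delta^{-1})\sum_{m\in I}\|y_m\|^2 .
\]

\item[(F3)] Let $\psi$ be a character of modulus at most $\log x$, and let $|t|\le2x$. By the Vinogradov--Korobov bound, $\DD(1,\psi n^{it};x)^2\ge\frac14\log\log x-O(1)$ unless $\psi$ is principal and $|t|\le1$. For $|t|\le1$ we have $\DD(1,n^{it};x)^2=\log(1+|t|\log x)+O(1)$.

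\item[(F4)] (\cite[Theorem 1.7]{MRT}.) Let $f$ be multiplicative, $|f|\le1$ and $X\ge H\ge10$. Let $m$ be the infimum of $\DD(f,\chi n^{it};X)^2$ over $|t|\le X$ and characters $\chi$ of modulus at most $\min(\log^{1/125}X,\log^5H)$. Uniformly in $\theta$,
\[
 \frac1{HX}\int_0^X\Big|\sum_{x\le n\le x+H}f(n)\ee(n\theta)\Big|\,dx\ll e^{-m/20}+\frac{\log\log H}{\log H}+\frac1{\log^{1/700}X}.
\]

\item[(F5)] (Shiu \cite{Shiu}.) If $g$ is multiplicative, $|g(p^j)|\le2$, $(a,r)=1$ and $r\le\sqrt x$, then
\[
 \sum_{n\le x,\ n\equiv a\,(r)}|g(n)|\ll\frac{x}{\varphi(r)\log x}\exp\Big(\sum_{p\le x}\frac{|g(p)|}p\Big).
\]
\end{enumerate}

\subsection{Averages over Products of Primes}

Let $V$ be a large integer constant, and put
\begin{gather*}
 L=\log N,\qquad \lambda=L^{1/(4V)},\qquad J=\lfloor V^{-1}\log\lambda\rfloor,\qquad Q=2^J,\qquad \varepsilon=Q^{-100},\\
 H=\lfloor\exp(\lambda^{1/2})\rfloor,\qquad Y=\exp(\lambda),\qquad P=\exp(\lambda^2).
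\end{gather*}
Thus $Q\le\lambda^{1/V}$, while $Q$ is at least a fixed positive power of $\log N$. For $1\le j\le J$, let $\mathcal P_j$ consist of the primes with $\lambda e^{(j-1)V}<\log p\le\lambda e^{jV}$. They lie in $(Y,P]$, and $V_j=\sum_{p\in\mathcal P_j}1/p=V+o(1)$. Let $\mathcal D$ be the set of products $d=p_1\cdots p_J$ with $p_j\in\mathcal P_j$; each is at most $P^2$. A \emph{random} $d\in\mathcal D$ has independent factors, with $p_j$ taking the value $p$ with probability $1/(pV_j)$.

\begin{proposition}\label{prop:decouple}
There is a constant $A_0$, independent of $V$, with the following property. Let $X\ge\sqrt N$ and $1\le h\le H$, and let $y_n$ $(n\in\mathbb Z)$ be vectors of norm at most $1$ in a real Hilbert space. Then
\[
 \Big|\frac1X\sum_{1\le n\le X}\sum_{d\in\mathcal D}\prod_{p\mid d}\Big(\one_{p\mid n}-\frac1p\Big)\langle y_{n+hd},y_n\rangle\Big|\le(A_0V^{3/4})^J .
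\]
\end{proposition}

We now fix $V\ge10^4$ so large that $2A_0V^{-1/4}\le2^{-100}$. The bound above is then at most $\varepsilon V_1\cdots V_J$.

Let $\rho_q$ be the uniform probability measure on the reduced fractions $a/q$ modulo $1$. For a measure $\rho$ write $\widehat\rho(h)=\int\ee(h\theta)\,d\rho$. The formula for Ramanujan sums gives
\begin{equation}\label{eq:ram}
 \widehat\rho_q(h)=\frac{\mu(r)}{\varphi(r)}\ll r^{-1/2},\qquad\text{where } r=\frac q{(q,h)}.
\end{equation}

\begin{proposition}\label{prop:primes}
For every $j$ and $\theta$ there are $\tau\in[0,1]$ and an integer $q\ge1$ such that
\[
 \E\,\ee(hp_j\theta)=\tau\widehat\rho_q(h)+O(\varepsilon/Q)\qquad\text{for all }1\le h\le H.
\]
\end{proposition}

Both propositions are proved in Appendix~\ref{sec:proofs}.

\section{Fourier Encoding of the Discrepancy Problem}\label{sec:encoding}

In this section $x_1,\dots,x_N$ are unit vectors of discrepancy at most $C\le Q^{1/100}$, and $x_n=0$ for all other $n$. Choose $d\in\mathcal D$ at random, and then an integer $\xi$ uniformly from $[0,N/d)$. For a positive integer $D\le H^{1/2}$ define, in the complexified space,
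\[
 \xh_D(\theta)=\frac DH\sum_{\xi<Dm\le\xi+H}x_{dDm}\,\ee(-m\theta),\qquad
 \alpha_q(D)=\E{\sum_a}^*\|\xh_D(a/q)\|^2 .
\]
The same window serves for every $D$, so orthogonality gives the exact identity
\begin{equation}\label{eq:lift}
 \xh_{Dt}(\theta)=\sum_{j=0}^{t-1}\xh_D\Big(\frac{\theta+j}t\Big).
\end{equation}

Small discrepancy makes frequencies near $0$ costly: energy at $1/q$ enters the squared partial sums with weight $q^2$. Propositions~\ref{prop:decouple} and~\ref{prop:primes} force energy to be shared equally among the fractions with a given denominator. Hence large denominators carry little energy. The next theorem, also proved in the appendix, makes this precise.

\begin{theorem}\label{th:structure}
For every $D\le H^{1/2}$ the following hold.
\begin{enumerate}
\item[(i)] $\E\|\xh_D(a/q)\|^2=\alpha_q(D)/\varphi(q)+O(\varepsilon)$ for $q\le Q^{10}$ and $(a,q)=1$.
\item[(ii)] $\sum_{q\le Q^{10}}q\,\alpha_q(D)\ll C^2$.
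\item[(iii)] $\sum_{2\le q\le Q}\alpha_q(D)=1+O(C^2/Q)$ and $\sum_{Q<q\le H^{1/10}}\alpha_q(D)\ll C^2/Q$.
\end{enumerate}
\end{theorem}

We next average over $D$. Let $\mathcal F$ be the set of products $\prod_{p\le Q}p^{k_p}$ with $0\le k_p<Q^{10}$. Its elements are at most $\exp(Q^{12})\le H^{1/10}$. A bar denotes the average over $D\in\mathcal F$. If $t\le Q^2$ has no prime factor above $Q$, then $t\mathcal F$ and $\mathcal F$ differ in a proportion $O(Q^{-9})$ of their elements.

\begin{proposition}\label{prop:average}
For $i=1$ and $i=2$,
\[
 \sum_{q\le Q,\ \omega(q)\ge i}\overline\alpha_q\ll\frac{C^2}{(\log Q)^i}.
\]
\end{proposition}

\begin{proof}
Let $q\le Q$ and $t\le Q^2$, with every prime factor of $t$ dividing $q$. As $a$ and $j$ vary, the points $(a/q+j)/t$ run once through the reduced fractions with denominator $qt$. By \eqref{eq:lift} and Cauchy--Schwarz, $\alpha_q(Dt)\le t\alpha_{qt}(D)$. Therefore
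\[
 \overline\alpha_q\le t\,\overline\alpha_{qt}+O(Q^{-9}).
\]
Let $q'$ be the product of the $i$ smallest prime factors of $q$. Let $t$ run over the products of one power $p^k\le Q$, $k\ge0$, of each of these primes. There are at least $(\log Q)^i/q'$ such $t$. Multiplying by $q'$ and summing gives
\[
 (\log Q)^i\sum_q\overline\alpha_q\le\sum_{q,t}q't\,\overline\alpha_{qt}+O(1)\le4\sum_{r\le Q^3}r\,\overline\alpha_r+O(1).
\]
In the last step, $r=qt$ determines $q'$, and the divisors of $r$ composed of those $i$ primes sum to at most $4r$. Theorem~\ref{th:structure}(ii) completes the proof.
\end{proof}

\subsection{Encoding of Multiplicativity}

For multiplicative sequences the local information can be made global. This step parallels \cite{Tao} and could also be based on the correlation estimates of \cite{TT}.

\begin{proposition}\label{prop:pretend}
There is an absolute constant $B\ge1$ with the following property. Let $f$ be a multiplicative $\pm1$ sequence of length $N$ and discrepancy at most $C$, where $2\le C\le Q^{1/100}$. Then some real primitive character $\chi$, of conductor at most $L$, satisfies
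\begin{equation}\label{eq:pretend}
 \sum_{p\le N,\ f(p)\ne\chi(p)}\frac1p\le B\log C .
\end{equation}
\end{proposition}

\begin{proof}
Extend $f$ to a multiplicative function on all positive integers. By Theorem~\ref{th:structure}(ii) and (iii), the fractions with denominator $O(C^2)$ carry energy at least $1/2$. One of them, $\theta$, therefore has $\E|\xh_1(\theta)|\ge\E|\xh_1(\theta)|^2\gg C^{-4}$. We have $x_{dm}=f(d)f(m)$ outside an expected proportion $O(J/Y)$ of the window. So for some $d$ the left side of (F4), with $X=N/d$ and frequency $-\theta$, is $\gg C^{-4}$. This yields $\chi$ of modulus at most $L$ and $|t|\le N$ with
\[
 \DD(f,\chi n^{it};N)^2\le80\log C+O(1).
\]
Since $f^2=1$, we get $\DD(1,\chi^2n^{2it};N)^2\le320\log C+O(1)$. By (F3), $\chi^2$ is principal and $|t|\le1/2$. Replacing a character by the primitive character inducing it at most doubles $\DD^2$. Hence (F3) also gives $\log(1+|t|L)\ll\log C$, and so $\DD(1,n^{it};N)^2\ll\log C$. It follows that $\DD(f,\chi;N)^2\ll\log C$, and we may take $\chi$ primitive.
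\end{proof}

\section{Results}\label{sec:results}

\subsection{Unrestricted Sequences}

If the discrepancy $C$ is at most $Q^{1/100}$, then Theorem~\ref{th:structure}(iii) and the case $i=1$ of Proposition~\ref{prop:average} give $C^2\gg\log Q$. As $\log Q\asymp\log\log N$, we obtain our first bound.

\begin{theorem}\label{th:hilbert}
Every sequence of $N$ unit vectors in a Hilbert space has discrepancy $\gg\sqrt{\log\log N}$.
\end{theorem}

For vectors, the contributions of different scales may be orthogonal, as in Example~\ref{ex:bcc}. For signs they can be made to add up.

\begin{theorem}\label{th:signs}
Every $\pm1$ sequence of length $N$ has discrepancy
\[
 \gg\frac{\log\log N}{(\log\log\log N)^2}.
\]
\end{theorem}

\begin{proof}
Put $\Lambda=\log Q$. We may assume that the discrepancy $C$ is at most $\Lambda/(\log\Lambda)^2$. Let
\[
 s=\frac1{\log\Lambda},\qquad U=\lfloor Q^{1/100}\rfloor,\qquad K=\Big\lfloor\frac{\Lambda}{30000\log\Lambda}\Big\rfloor .
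\]
For $p\le\Lambda^2$ and $1\le i\le K$, let $q_{p,i}$ be the least power of $p$ exceeding $U^{0.9}\Lambda^{20i}$. Let $\mathcal Q$ be the set of these numbers. Then $|\mathcal Q|\le\Lambda^3$, all $q_{p,i}$ are at most $U$, and $q_{p,i'}/q_{p,i}\ge\Lambda^{18(i'-i)}$ for $i'>i$.

\emph{Large coefficients occur at every scale.} For a prime power $q$ define
\[
 \beta_q(D)=\E{\sum_a}^*\big(|\xh_D(a/q)|-s/q\big)_+ .
\]
For $0\le y\le2$ and $z>0$ we have $y^2\le4z^2+4(y-z)_+$. Thus $\alpha_q\le4s^2/q+4\beta_q$. By Theorem~\ref{th:structure} and the case $i=2$ of Proposition~\ref{prop:average}, the sum of $\overline\alpha_q$ over prime powers $q\le\Lambda^2$ is $1-o(1)$. So the sum of $\overline\beta_q$ over the same $q$ is at least $1/9$.

If $q$ and $t$ are powers of the same prime, then \eqref{eq:lift} and the triangle inequality give $\beta_q(Dt)\le\beta_{qt}(D)$. Hence $\overline\beta_q\le\overline\beta_{qt}+O(Q^{-8})$ for $qt\le Q$. Each prime has $O(\log\Lambda)$ powers up to $\Lambda^2$, so for every $i$
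\begin{equation}\label{eq:beta}
 \sum_{p\le\Lambda^2}\overline\beta_{q_{p,i}}\gg\frac1{\log\Lambda}.
\end{equation}

\emph{Moving the coefficients to $1/q$.} Choose $D\in\mathcal F$ uniformly, and independently a uniform prime $r\in(R,2R]$, where $R=\exp(Q^{1/2})$. Include these choices in $\E$, and write $z(\theta)=\xh_{Dr}(\theta)$. Let $q\in\mathcal Q$, and let $r^*$ be the inverse of $r$ modulo $q$. In the expansion \eqref{eq:lift} of $z(1/q)$, one frequency is $r^*/q$ and the others have denominator $qr$. By Cauchy--Schwarz and Theorem~\ref{th:structure}(iii),
\[
 \E|z(1/q)-\xh_D(r^*/q)|^2\le\E\,r\alpha_{qr}(D)\ll\frac{C^2\log R}{Q}\ll Q^{-2/5}.
\]
By (F1), $r^*$ takes each reduced value with probability at least $1/(2\varphi(q))$. Consequently
\[
 \E\big(q|z(1/q)|-s\big)_+\ge\tfrac12\overline\beta_q-O(UQ^{-1/5}).
\]
Put $\Psi=\sum_{q\in\mathcal Q}(q|z(1/q)|-s)_+$. Then $\E\Psi\gg K/\log\Lambda$ by \eqref{eq:beta}. Partial summation gives $|z(1/q)|\ll C/q$, so always $\Psi\ll\Lambda^4$. It follows that
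\begin{equation}\label{eq:psi}
 \Psi\gg K/\log\Lambda\quad\text{with probability}\gg\Lambda^{-4}.
\end{equation}

\emph{A Riesz product.} Define
\[
 T(m)=\frac1U\sum_{\ell=1}^U\sum_{h=1}^{\ell}x_{dDr(m+h)},\qquad
 \kappa(\theta)=\frac1U\sum_{\ell=1}^U\sum_{h=1}^{\ell}\ee(h\theta).
\]
Then $|T|\le2C$ and $|\kappa(\theta)|\le\min(U,\|\theta\|^{-1})$. Summing the geometric series shows that $|\kappa(1/q)|\ge q/(4\pi)$ for $2\le q\le U$. The mean of $T(m)\ee(-m\theta)$ over the window defining $z$ is $\kappa(\theta)z(\theta)+O(H^{-1/3})$.

For $\eta\in\{0,\pm1\}^{\mathcal Q}$ let $|\eta|$ be the size of its support, and let $\theta_\eta=\sum_q\eta_q/q$. The denominator of $\theta_\eta$ is the least common multiple of the support. It is at most $H^{1/10}$ if $|\eta|\le K$. Set
\[
 \Xi=\sum_{2\le|\eta|\le K}2^{-|\eta|}\,|\kappa(\theta_\eta)z(\theta_\eta)|.
\]
Given $\mathcal S\subseteq\mathcal Q$ with $|\mathcal S|\le K$, choose $c_q$ of modulus $1$ with $c_q\kappa(1/q)z(1/q)\ge0$. The product
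\[
 \prod_{q\in\mathcal S}\big(1+\operatorname{Re}c_q\ee(-m/q)\big)
\]
is non-negative and has mean $1+o(1)$ over the window. Multiply it by $T(m)$, average, and expand. The constant term contributes $\kappa(0)z(0)=o(1)$. We obtain, for every outcome and every such $\mathcal S$,
\begin{equation}\label{eq:riesz}
 \sum_{q\in\mathcal S}q\,|z(1/q)|\ll C+\Xi .
\end{equation}

It remains to bound $\Xi$. By Theorem~\ref{th:structure}, every reduced fraction with $q\le H^{1/10}$ has
\[
 \E|z(a/q)|^2\ll\frac{C^2}{q\varphi(q)}+\frac{C^2}Q .
\]
If the support of $\eta$ involves two different primes, the denominator exceeds $U^{1.8}$, so $\E|z(\theta_\eta)|\ll U^{-3/2}$. There are at most $\Lambda^{4K}\le U^{1/50}$ vectors $\eta$ in all. These terms therefore contribute $O(U^{-1/3})$ to $\E\,\Xi$.

Otherwise the support consists of powers of one prime, with least element $q_{p,i}$ and greatest element $q_{p,i'}$, where $i<i'$. Then $|\kappa(\theta_\eta)|\ll q_{p,i}$ and $\E|z(\theta_\eta)|\ll C/q_{p,i'}$. For given $p,i,i'$ the weights $2^{-|\eta|}$ sum to at most $2^{i'-i}$. Altogether
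\[
 \E\,\Xi\ll U^{-1/3}+C\Lambda^2K\Lambda^{-18}\ll\Lambda^{-14}.
\]

By Markov's inequality and \eqref{eq:psi}, some outcome has $\Xi\le1$ and $\Psi\gg K/\log\Lambda$. Consider the $q\in\mathcal Q$ with $q|z(1/q)|>s$. If there are at most $K$ of them, let $\mathcal S$ contain them all; otherwise let it contain $K$ of them. In either case \eqref{eq:riesz} gives $C\gg K/\log\Lambda\gg\Lambda/(\log\Lambda)^2$.
\end{proof}

\subsection{Multiplicative Sequences}

Proposition~\ref{prop:pretend} says that a multiplicative sequence of small discrepancy resembles a character. If it differs from the character at many small primes, we can line these differences up in one short interval. If it does not, we can compute its Fourier coefficients directly.

\begin{theorem}\label{th:mult}
There is an absolute constant $c>0$ such that, for all large $N$, every multiplicative $\pm1$ sequence of length $N$ has discrepancy at least $(\log N)^c$.
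\end{theorem}

\begin{proof}
Let $C=L^c$ and $K=\lceil C^{2B+2}\rceil$, with $c$ so small that $C\le Q^{1/100}$ and $K\le L^{1/100}$. Suppose that $f$ has discrepancy at most $C$. Take $\chi$, of conductor $q\le L$, from Proposition~\ref{prop:pretend}. Extend $f$ to a multiplicative $\pm1$ function with $f(p)=\chi(p)$ for $p>N$. Put $Z=\exp(L^{1/2})$. Call $p$ \emph{exceptional} if $p\nmid q$ and $f(p^j)\ne\chi(p)^j$ for some $p^j\le Z$.

\emph{Case 1: there are at least $2K$ exceptional primes.} Choose distinct exceptional primes $p_1,\dots,p_K>K$, with witnessing exponents $j_i$. Put $w_i=p_i^{j_i}$ if $f(i)=-1$, and $w_i=1$ otherwise. In both cases $f(i)f(w_i)\chi(w_i)=1$. Consider the integers $x$ satisfying
\[
 x\equiv0\pmod{(qK!)^2},\qquad x+i\equiv w_i\pmod{p_iw_i}\quad\text{whenever }w_i>1 .
\]
They form a residue class to an even modulus $M\le\exp(L^{0.52})$. For $1\le i\le K$ we have $x+i=iw_ir_i$, where $r_i$ is coprime to $M$ and $w_ir_i\equiv1\pmod q$. Therefore
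\begin{equation}\label{eq:aligned}
 f(x+i)=(f\chi)(r_i).
\end{equation}

Let $g$ be the multiplicative function, supported on integers coprime to $M$, such that $(f\chi)(r)=\sum_{a\mid r}g(a)$ for $(r,M)=1$. Then $|g(p^j)|\le2$, and \eqref{eq:pretend} gives $\sum_a|g(a)|/a\ll C^{2B}$. Put $\gamma(t)=\sum_{a\le t}g(a)/a$ and $\sigma=1+L^{-0.9}$. We have
\[
 (\sigma-1)\int_1^\infty\frac{\gamma(t)}{t^{\sigma}}\,dt
 =\prod_{p\nmid M}(1-p^{-\sigma})\sum_{j\ge0}\frac{(f\chi)(p^j)}{p^{j\sigma}}\gg C^{-2B},
\]
because each factor is at least $1-2/p^2$ if $f(p)=\chi(p)$, and at least $1-2/p$ otherwise. The part of the left side with $t\notin[2\exp(L^{0.8}),\sqrt N]$ is $O(C^{2B}L^{-0.1})$. So some integer $t\in[\exp(L^{0.8}),\sqrt N]$ has $\gamma(t)\gg C^{-2B}$.

Let $x$ run over the first $n=tM^2$ positive members of its class; then $x+K\le N$. For fixed $i$, the number $r_i$ runs over $n$ consecutive members of a reduced class modulo $M_i=M/(iw_i)$, all at most $2nM_i$. The divisors $a\le t$ contribute
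\[
 n\gamma(t)+O(tC^{2B})
\]
to $\sum_x(f\chi)(r_i)$. For $a>t$ write $r_i=ak$, so that $k\le2nM_i/t\le2M^3$. For each $k$, the number $a$ lies in one reduced class modulo $M_i$. By (F5), these divisors contribute
\[
 \ll\sum_{k\le2M^3}\frac{nM_i}{k\,\varphi(M_i)}\cdot\frac{C^{2B}}{L^{0.8}}\ll nC^{2B}L^{-1/4}.
\]
By \eqref{eq:aligned}, the average of $f(x+1)+\dots+f(x+K)$ is thus $\gg KC^{-2B}\ge C^2$. This is impossible, since each such sum is at most $2C$.

\emph{Case 2: there are fewer than $2K$ exceptional primes.} We use only the values of $f$ up to $Z$. So we may assume that $f(p^j)=\chi(p)^j$ for all $j$ whenever $p\nmid q$ is not exceptional. Put
\[
 F_p=\sum_{j\ge0}\frac{f(p^j)\chi(p)^j}{p^j},\qquad \gamma=\prod_{p\text{ exceptional}}\Big(1-\frac1p\Big)|F_p| .
\]
The factor at an odd prime is at least $1-2/p$. If $2$ is exceptional, consider also the multiplicative function $n\mapsto f(2)f(2n)$. It agrees with $f$ on odd integers, and its partial sums up to $Z/2$ are bounded by $C$. Its local sum $F_2'$ satisfies $F_2=1\pm F_2'/2$. Replacing $f$ by this function if necessary, we may assume $|F_2|\ge2/3$. Hence $\gamma\gg(\log K)^{-2}$.

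Write $f=g*\chi$. The function $g$ is supported on products of exceptional primes and primes dividing $q$, so $\sum_a|g(a)|a^{-1/2}\le Z^{1/10}$. Let $k\ge0$ satisfy $q^{k+1}\le Z^{1/20}$, and put $\theta_k=q^{-k-1}$. Since $\chi$ is primitive, the periodic function $m\mapsto\chi(m)\ee(-am\theta_k)$ has mean zero unless $a=q^ka'$ with $(a',q)=1$. In that case its mean is $\chi(a')$ times a constant of modulus $q^{-1/2}$. Also $g(q^k)=\pm1$ and $|\sum_{a'}g(a')\chi(a')/a'|=\gamma$. With $Z'=\lfloor Z/2\rfloor$ we obtain
\[
 \Big|\sum_{n\le Z'}f(n)\ee(-n\theta_k)\Big|=\gamma q^{-k-1/2}Z'+O(Z^{3/4}).
\]
For $q=1$ this already contradicts the bound on the partial sums $S(n)$ of $f$. For $q>1$, partial summation gives $|\sum_{n\le Z'}S(n)\ee(-n\theta_k)|\gg\gamma Z'$. There are $\gg L^{1/2}/\log L$ admissible $k$, and the $\theta_k$ are $Z^{-1/20}$-separated. So (F2) gives $C^2\gg L^{1/2}/(\log L)^5$, again a contradiction.
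\end{proof}

\subsection{Sequences of Sublogarithmic Discrepancy}

Our last result assumes the following weak form of Cram\'er's conjecture for progressions. It is unproved.

\medskip
\noindent\textbf{Hypothesis (P).} \emph{For every $\eta>0$ and all sufficiently large $x$, the interval $(x,x+x^\eta]$ contains a prime $\equiv1$ and a prime $\equiv2\pmod3$.}
\medskip

We start from Example~\ref{ex:bcc} and change signs at a sparse set of primes, so as to cancel the terms with large $k$. Each change disturbs later partial sums. We keep these disturbances under control by letting the density of changes grow slowly.

\begin{theorem}\label{th:upper}
Assume (P). Then there are completely multiplicative $\pm1$ sequences of length $N$ and discrepancy $o(\log N)$. Moreover, there is an infinite $\pm1$ sequence whose first $N$ terms have discrepancy $o(\log N)$.
\end{theorem}

\begin{proof}
Fix $0<\eta<1/10$. We construct a sequence of discrepancy $O(\eta\log N)$, with an absolute implied constant, for all large $N$. Put
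\begin{gather*}
 C=\eta\log N,\qquad\sigma=\eta/2,\qquad A=10\zeta(1+\sigma),\\
 \delta(x)=N^{-\eta}x^\sigma,\qquad G=N^{\sigma\eta/10},\qquad x_0=N^{3\eta}.
\end{gather*}
Let $M\ge4$ be a large integer depending on $\eta$. Starting at $x_0$ and continuing until $2N$ is passed, form two partitions of the line. One consists of \emph{cells} $(x,x+1/\delta(x)]$, and the other of \emph{blocks} $(x,x+AC/\delta(x)]$.

\emph{Choosing candidate primes.} Pack each cell with as many disjoint intervals of length $G$ as possible. By (P), we can pick one representative prime of each class modulo $3$ in each interval. For each cell and class, select one representative uniformly and independently, and call it a \emph{candidate}. A representative $p$ is selected with probability at most $2G\delta(p)$.

Call $n$ \emph{noisy} if it has a candidate factor $p<n/M$. Let $I$ be a block starting at $x$. As $|I|<x_0$, each candidate has at most one multiple in $I$. The number of noisy $n\in I$ is therefore bounded by a sum of independent indicators, one for each cell and class. We estimate its mean by writing $n=mp$ with $m>M$.

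For $m\le|I|/G$, the interval $I/m$ contains $O(|I|/(mG))$ representatives, which contribute $O(ACm^{-1-\sigma})$. For $m>|I|/G\ge N^{\eta/4}$, there are $O(|I|/\eta)$ pairs $(n,p)$ in total, each of probability $O(G\delta(x)N^{-\sigma\eta/4})$. The mean is thus $O(ACM^{-\sigma}/\sigma)+o(1)$. For large $M$ this is below $e^{-1-2/\eta}C$. By Chernoff's bound, $I$ contains more than $C$ noisy integers with probability at most $N^{-2}$. We fix a selection for which this happens in no block.

\emph{The effect of changing signs.} Let $f$ be completely multiplicative and equal to $b$ at all primes except some candidates, to be chosen below. Put $h(p)=f(p)-b(p)$, let $h=0$ off the primes, and put $u(x)=\sum_{p\le x}h(p)$. The quantity
\[
 w(n)=f(n)-b(n)-\sum_{m\mid(n,M!)}b(m)h(n/m)
\]
vanishes unless $n$ is noisy, and $|w(n)|\le4$. Choose $k$ with $N^{2\eta}\le3^k<3N^{2\eta}$. By Example~\ref{ex:bcc}, $S_b(x)=S_b(x/3^k)+O(C)$. Hence
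\begin{equation}\label{eq:split}
 \sum_{n\le x}f(n)=\sum_{m\mid M!}b(m)u(x/m)+T(x)+O(C),
\end{equation}
where $T(x)=S_b(x/3^k)+\sum_{n\le x}w(n)$. The function $T$ is $O(C)$ on $[0,x_0]$ and varies by at most $4C+1$ on each block. All candidate factors of a noisy $n$ are below $n/M$, so $T(x)$ depends only on the choices at primes below $x/M$.

Let $\widetilde T$ vanish on $[0,x_0]$, equal $T-T(x_0)$ at the ends of the blocks, and be linear in between. Then $T-\widetilde T=O(C)$ and $|\widetilde T'(x)|\le5\delta(x)/A$.

Let $b'$ be the Dirichlet inverse of $b(m)\one_{m\mid M!}$. Its non-trivial Euler factors have the form $(1-z)/(1-z^{a+1})$ with $z=b(p)p^{-s}$ and $a\ge1$, so $|b'|\le1$. Define $v(x)=-\sum_mb'(m)\widetilde T(x/m)$. Then
\begin{equation}\label{eq:inverse}
 \sum_{m\mid M!}b(m)v(x/m)=-\widetilde T(x),\qquad |v'(x)|\le\frac{5\zeta(1+\sigma)}A\,\delta(x)=\frac{\delta(x)}2 .
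\end{equation}
In particular, $v$ varies by at most $1$ on each cell.

\emph{Choosing the signs.} We treat the cells meeting $[1,N]$ from left to right. The value $v(x)$ depends only on the choices below $2x/M$. So its value at the end of a cell is known when we enter the cell. By changing the sign at one of the two candidates, or at neither, we can increase $u$ by $2$, $-2$ or $0$. We can therefore keep $|u-v|\le1$ at the end of every cell, and then $|u-v|\le4$ throughout $[0,N]$. By \eqref{eq:split} and \eqref{eq:inverse}, the partial sums of $f$ are $O(M!+C)=O(\eta\log N)$.

For the infinite sequence, take sequences of length $N_j=2^{2^j}$ and discrepancy $C_j=o(2^j)$, and use the $j$th of them on $(N_{j-1},N_j]$. The first $N_j$ terms then have discrepancy at most $O(1)+2\sum_{i\le j}C_i=o(2^j)$.
\end{proof}

Table~\ref{tab:results} collects the bounds. The unconditional upper bounds are those of Example~\ref{ex:bcc}.

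\begin{table}[t]\centering
\begin{tabular}{@{}llll@{}}
\toprule
Sequences & Lower bound & Upper bound & Under (P)\\
\midrule
Unit vectors & $\sqrt{\log\log N}$ & $\sqrt{\log N}$ & \\[2pt]
Unrestricted $\pm1$ & $\log\log N/(\log\log\log N)^2$ & $\log N$ & $o(\log N)$\\[2pt]
Multiplicative & $(\log N)^c$ & $\log N$ & $o(\log N)$\\[2pt]
Completely multiplicative & $(\log N)^c$ & $\log N$ & $o(\log N)$\\
\bottomrule
\end{tabular}
\caption{Least discrepancy at length $N$, up to constant factors\label{tab:results}}
\end{table}

\section{Conclusions}\label{sec:concl}

For multiplicative and completely multiplicative sequences, the least discrepancy lies between two powers of $\log N$. Equivalently, the maximal length of such a sequence of discrepancy $C$ lies between $\exp(c'C)$ and $\exp(C^{O(1)})$, for some $c'>0$. Our exponent $c$ is very small, and the results give no numerical information for small $C$.

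We have not determined the true order of growth. For unrestricted sequences an exponential gap remains. Our argument reaches only denominators that are a power of $\log N$, and gains about a constant from each scale, so it stops at $\log\log N$. We also do not know how to remove Hypothesis (P) from Theorem~\ref{th:upper}. The completely multiplicative sequences in that theorem depend on $N$. A single infinite completely multiplicative sequence may still be forced to have partial sums of size $\log N$ infinitely often.

\appendix

\section{Proofs of Technical Results}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:decouple}]
In this proof, $A_1,A_2$ are constants independent of $V$.

\emph{Two random models.} Give each prime $p\in\bigcup_j\mathcal P_j$ two residues $b_p^+,b_p^-$ modulo $p$, and put
\[
 \sigma_p(n)=\one_{n\equiv b_p^+}-\one_{n\equiv b_p^-},\qquad\sigma(n,d)=\prod_{p\mid d}\sigma_p(n).
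\]
In the \emph{independent model}, all the residues are independent and uniform. In the \emph{arithmetic model}, the $b_p^-$ are independent and uniform, while $b_p^+\equiv-a$ for a single independent integer $a$, uniform in $[1,X]$. By the Chinese remainder theorem, the two probabilities of an event involving only $k$ primes differ by
\begin{equation}\label{eq:crt}
 O(P^k/X).
\end{equation}
Here $X\ge\exp(\lambda^{4V}/2)$.

Averaging over the $b_p^-$ turns $\sigma(n,d)$ into $\prod_{p\mid d}(\one_{p\mid a+n}-1/p)$. Let $W=\lfloor P^4\rfloor$. Up to $o(1)$, the sum to be estimated is the expectation, in the arithmetic model, of
\begin{equation}\label{eq:window}
 \frac1W\sum_{n=1}^W\sum_{d\in\mathcal D}\sigma(n,d)\langle y_{a+n+hd},y_{a+n}\rangle .
\end{equation}

Say that $p$ \emph{marks} $n$ if $\sigma_p(n)\ne0$. In the independent model this has probability at most $2/p$. Form a graph on $\mathbb Z$ by joining $n$ to $n+hd$, with \emph{label} $d$, whenever $\sigma(n,d)\ne0$. Note that $\sigma(n,d)=\sigma(n+hd,d)$. If $\omega_j(n)$ primes of $\mathcal P_j$ mark $n$, then $n$ has degree $2\prod_j\omega_j(n)$.

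\emph{Discarding vertices.} Call $n$ \emph{heavy} if it has more than $20VJ$ marks, and \emph{light} otherwise. A light vertex has degree at most $\Delta=2(20V)^J\le\lambda$. An edge at a heavy vertex comes with at least $k=19VJ$ further marks. Summing over the label and over sets of $k$ further primes gives
\[
 \E\big[\deg(n)\one_{n\text{ heavy}}\big]\le2(3V)^J\frac{(3VJ)^k}{k!}+o(1)\le1 .
\]
By \eqref{eq:crt}, this holds in both models.

A \emph{path} is a walk that never immediately retraces an edge; it may revisit vertices. A path is \emph{regular} if, for every prime, the steps whose labels it divides are consecutive. Call $n$ \emph{bad} if it is the start of a path of length at most $2V$, through light vertices, that is irregular but has only regular proper subpaths. We claim that $n$ is bad with probability at most $Y^{-1/2}$.

Let such a path have steps $\epsilon_thd_t$, with $\epsilon_t=\pm1$ and $1\le t\le r$. Then $r\ge3$, and some prime $p$ divides $d_1$ and $d_r$ but no other $d_t$. The first $r-1$ steps form a regular path, and $p$ marks two vertices that differ by $h\Sigma$, where $\Sigma=\sum_{t=2}^{r-1}\epsilon_td_t$. Since $h<p$, the independent model gives these marks probability at most
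\[
 \frac2p\Big(\one_{p\mid\Sigma}+\frac1p\Big)\prod_{p'}\frac2{p'} ,
\]
where $p'$ runs over the other distinct primes of $d_1,\dots,d_{r-1}$.

Fix $r$, the signs, the index $j$ with $p\in\mathcal P_j$, and the steps at which each of the $J$ prime factors changes. There are $\lambda^{O(1)}$ such patterns. For a given pattern and $p$, the sum $\Sigma$ is a multilinear polynomial of degree $J$ in the primes $p'$. Two steps give the same monomial only if the label is constant between them, and then their signs agree. So the polynomial is non-zero modulo $p$.

Drop the distinctness of the $p'$, and choose them independently from their sets $\mathcal P_j$, with weights proportional to $1/p'$. Each lies in a given class modulo $p$ with probability at most $\lambda^2/Y$. By the Schwartz--Zippel lemma, $p\mid\Sigma$ with probability at most $J\lambda^2/Y$. The normalising factors are at most $(3V)^{2VJ}=\lambda^{O(1)}$. The total is thus $\lambda^{O(1)}/Y$. There are only $P^{O(V)}$ step sequences, so \eqref{eq:crt} gives the claim in both models.

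Call a vertex \emph{good} if it is light and not bad. Every path of length at most $2V$ through good vertices is regular, since an irregular path contains a minimal irregular subpath. Let $\mathbf A$ be the symmetric $W\times W$ matrix with entries $\sigma(n,d)$ on the edges joining good vertices of $[1,W]$, and zero elsewhere. The edges that meet a heavy or bad vertex, or leave $[1,W]$, contribute $O(1)$ in expectation to \eqref{eq:window}. The other edges contribute at most $\|\mathbf A\|$. It suffices to show that $\E\|\mathbf A\|\ll(A_2V^{3/4})^J$ in the arithmetic model.

\emph{Cancellation.} Let $\ell\in[4\lambda^2,5\lambda^2]$ be a multiple of $2V$. Expand $\operatorname{tr}\mathbf A^\ell$ as a sum over starting points and closed sequences of $\ell$ steps. Each term $F$ is the product of the $\ell$ factors $\sigma(n,d)$ and the indicator that all visited vertices are good.

Interchanging $b_p^+$ and $b_p^-$ preserves the independent model and all marks, hence also goodness, but changes the sign of $\sigma_p$. So $\E F=0$ in that model if some prime divides exactly one label. The remaining walks use at most $J\ell/2$ distinct primes. We show that, for any values of the residues, the number of such walks through good vertices from a given start is at most
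\begin{equation}\label{eq:count}
 (A_2V^{3/4})^{J\ell}.
\end{equation}

\emph{Counting walks.} Cut the walk into blocks of $V$ steps. In each block, cancel retraced edges until a path remains, and call this path the \emph{spine} of the block. Let $s$ be the total length of the spines. The other $\ell-s$ steps form nested pairs, each consisting of an outward step and its reversal. Given the spines, there are therefore at most $3^\ell\Delta^{(\ell-s)/2}$ walks.

The number of sequences of spines of total length $s$ is at most $2^\ell\Delta^s$. We claim that it is also at most $(A_1V^{1/2})^{J\ell}$. Using the first bound for $s\le\ell/2$ and the second for $s>\ell/2$ gives \eqref{eq:count}.

To prove the claim, give each distinct prime in a sequence of spines the weight $1/V$. Every relevant sequence then has weight at least $V^{-J\ell/2}$. It suffices to show that, given the earlier spines, the choices for the next one have total additional weight at most $A_1^{JV}$.

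Call a prime \emph{old} if it occurs in an earlier spine; there are at most $J\ell$ old primes. Let $t$ be the last step of the next spine at which an old prime $p$ makes its first appearance in that spine, with $t=0$ if there is none. Then $p$ determines $t$ and the first $t-1$ steps. Indeed, suppose that two different paths from the same vertex avoid $p$, and that each is continued by an edge whose label contains $p$. Follow the first backwards and the second forwards, deleting their common initial segment. The result is an irregular path of length at most $2V$ through good vertices, which is impossible. So the first $t$ steps can be chosen in at most $1+J\ell\Delta\le e^{9VJ}$ ways.

At each later step, every prime of the label either repeats the preceding step's prime or has never appeared before. This follows from regularity and the choice of $t$. The choices for such a step, at a vertex $n$, have total weight at most
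\[
 2\prod_j\big(1+\omega_j(n)/V\big)\le2\cdot21^J .
\]
The next spine thus has total weight at most $e^{9VJ}(V+1)(2\cdot21^J)^V\le A_1^{JV}$, as required. Hence, in the independent model, $\E\operatorname{tr}\mathbf A^\ell\le W(A_2V^{3/4})^{J\ell}$.

\emph{Comparing the models.} To \emph{inspect} a vertex $n$ is to learn all the values $\sigma_p(n)$ if $n$ is light, and only the answer ``heavy'' otherwise. There are at most $\exp(\lambda^3)$ possible answers. A term $F$ can be evaluated by inspecting the vertices of the walk and exploring to distance $2V$ from them through light vertices. This takes at most $T=\lambda^{2V+3}$ inspections.

Sum over the possible sequences of answers, and write the indicator of ``heavy'' as $1$ minus the indicators of the light answers. This expresses $F$ as a signed sum of at most $\exp(2\lambda^3T)$ indicators of events. Each event prescribes all the $\sigma_p(n)$ for $n$ in a set $S$ with $|S|\le T$, and at most $20VJT$ of the prescribed values are non-zero.

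Such an event is a condition on at most $20VJT$ primes, together with the condition that no other prime marks a point of $S$. Expand the latter by inclusion--exclusion, stopping just before order $k=\lceil\lambda^4T\rceil$. By Bonferroni's inequalities, the error is at most the sum of order $k$. In the independent model this sum is at most $(3VJT)^k/k!\le e^{-k}$. There are at most $(k+1)P^k$ terms of order at most $k$, each involving at most $2k$ primes. By \eqref{eq:crt}, the two probabilities of the event differ by
\[
 O(e^{-k}+kP^{3k}/X)=O(e^{-k}).
\]
The trace has $\exp(O(\lambda^4))$ terms $F$, so its expectations in the two models differ by $o(1)$. Finally, $\E\|\mathbf A\|\le(\E\operatorname{tr}\mathbf A^\ell)^{1/\ell}$ and $W^{1/\ell}\le e$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:primes}]
Put $Z=Q/\varepsilon\le\lambda^{1/10}$. We use (F1) with partial summation. If no $h\theta$ with $1\le h\le H$ is within $Y^{-1/2}$ of a fraction with denominator at most $Z^2$, we can take $\tau=0$.

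Otherwise $\theta=a/q+\beta$, with $(a,q)=1$, $q\le HZ^2$ and $|\beta|\le Y^{-1/2}$. Let $\tau$ be the probability that $p_j|\beta|\le1/(HZ)$. Fix $h\le H$ and put $r=q/(q,h)$. Since $HZ^4(H+1)<Y^{1/2}$, the only fraction with denominator at most $Z^2$ that can be within $Y^{-1/2}$ of $h\theta$ is $ha/q$.

If $r>Z^2$, both $\E\,\ee(hp_j\theta)$ and $\widehat\rho_q(h)$ are $O(1/Z)$. Suppose that $r\le Z^2$. The primes with $p|\beta|\le1/(HZ)$ have $\ee(hp\beta)=1+O(1/Z)$, so they contribute $\tau\mu(r)/\varphi(r)+O(1/Z)$. Those with $p|\beta|>Z^2$ contribute $O(1/Z)$. The primes in between have total probability $O(\log(HZ^3)/\log Y)=O(1/Z)$. Now apply \eqref{eq:ram}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:structure}]
Let $\mu_t$ be the measure on $\mathbb R/\mathbb Z$ with density $\frac tN\|\sum_mx_{tm}\ee(-m\theta)\|^2$. Then
\[
 \widehat\mu_t(h)=\frac tN\sum_m\langle x_{t(m+h)},x_{tm}\rangle .
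\]
Put $\nu=\E\,\mu_{dD}$, a positive symmetric measure of mass $1-O(N^{-1/2})$. By Parseval's identity and the discrepancy bound,
\begin{equation}\label{eq:energy}
 \int\Big|\sum_{h=1}^k\ee(h\theta)\Big|^2d\nu\ll C^2\qquad(1\le k\le H).
\end{equation}

For $I\subseteq\{1,\dots,J\}$ write $d_I=\prod_{j\in I}p_j$. Apply Proposition~\ref{prop:decouple} with $y_n=x_{Dn}$ and $X=N/D$, and expand the product. After division by $V_1\cdots V_J$ we get
\[
 \sum_I(-1)^{|I|}\,\E\,\widehat\mu_{Dd/d_I}(hd_I)=O(\varepsilon)\qquad(1\le h\le H).
\]
The term with $I=\emptyset$ is $\widehat\nu(h)$. In any other term, choose $j\in I$. The measure $\mu_{Dd/d_I}$ does not depend on $p_j$, so we may average over $p_j$ inside the integral, using Proposition~\ref{prop:primes}. This gives real numbers $a_q$, independent of $h$, with
\begin{equation}\label{eq:expansion}
 \widehat\nu(h)=\sum_qa_q\widehat\rho_q(h)+O(\varepsilon)\quad(1\le|h|\le H),\qquad\sum_q|a_q|\le Q .
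\end{equation}

(i) Let $H'=\lfloor H/D\rfloor$ and $\Phi(\theta)=|H'^{-1}\sum_{h\le H'}\ee(h\theta)|^2$. By Parseval's identity,
\begin{equation}\label{eq:kernel}
 \E\|\xh_D(\theta_0)\|^2=\int\Phi(\theta-\theta_0)\,d\nu+O(H^{-1/2}).
\end{equation}
For a reduced fraction $a/q$ with $q\le Q^{10}$, and any $r\ge1$, we have
\[
 \int\Phi(\theta-a/q)\,d\rho_r=\frac{\one_{r=q}}{\varphi(q)}+O(H^{-1/10}).
\]
For $r\le H^{1/4}$ this follows from $\Phi(\theta)\ll(H'\|\theta\|)^{-2}$ and the spacing $1/(qr)$ between distinct fractions. For larger $r$, expand $\Phi$ and use \eqref{eq:ram}: the integral is
\[
 \ll\frac1{H'}+\frac1{H'}\sum_{1\le h\le H'}\Big(\frac{(r,h)}r\Big)^{1/2}\ll\frac1{H'}+r^{-2/5}.
\]
The Fourier coefficients of $\Phi$ have absolute sum $1$, and the constant one is $1/H'$. So \eqref{eq:expansion} and \eqref{eq:kernel} give $\E\|\xh_D(a/q)\|^2=a_q/\varphi(q)+O(\varepsilon)$. This proves (i), and shows that $\alpha_q(D)=a_q+O(q\varepsilon)$.

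(ii) Averaging \eqref{eq:energy} over $k$ gives $\int\min(H,\|\theta\|^{-1})^2\,d\nu\ll C^2$. Moreover,
\[
 \sum_{2\le q\le Q^{10}}q^2\Phi(\theta-1/q)\ll\min(H,\|\theta\|^{-1})^2 .
\]
Indeed, $\theta$ is within $H^{-1/4}$ of at most one of the points $1/q$, for which $q\asymp\|\theta\|^{-1}$, and the other terms sum to $O(1)$. Integrating and using (i), we obtain $\sum_{2\le q\le Q^{10}}q^2\alpha_q(D)/\varphi(q)\ll C^2$. Also $\alpha_1(D)\ll\varepsilon$, by \eqref{eq:energy} and \eqref{eq:kernel}. This proves (ii).

(iii) Let $F(\theta)=Q^{-1}|\sum_{h\le Q}\ee(h\theta)|^2$, so that $0\le F\le Q$. By \eqref{eq:energy} and \eqref{eq:expansion},
\[
 \frac{C^2}Q\gg\int F\,d\nu=1+\sum_qa_q\Big(\int F\,d\rho_q-1\Big)+O(Q\varepsilon).
\]
For $q>Q^{10}$ the bracket is $O(Q^{-7/2})$ by \eqref{eq:ram}, so these terms contribute $O(Q^{-5/2})$. For $q\le Q^{10}$ we use $a_q=\alpha_q(D)+O(q\varepsilon)$, together with $\alpha_q(D)\ge0$ and $F\ge0$. It follows that
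\[
 \sum_{q\le Q^{10}}\alpha_q(D)\ge1-O(C^2/Q).
\]
By (ii) and the bound on $\alpha_1(D)$, the same holds for the sum over $2\le q\le Q$. Finally, (F2) gives $\sum_{q\le H^{1/10}}\alpha_q(D)\le1+O(H^{-1/4})$. Both assertions of (iii) follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} Y. Bilu and N. Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica}, 26:495--519, 2006.

\bibitem{BCC} P. Borwein, S. K. K. Choi and M. Coons. Completely multiplicative functions taking values in $\{-1,1\}$. \emph{Trans. Amer. Math. Soc.}, 362:6279--6291, 2010.

\bibitem{Erdos} P. Erd\H{o}s. Some unsolved problems. \emph{Michigan Math. J.}, 4:291--300, 1957.

\bibitem{EG} P. Erd\H{o}s and R. L. Graham. \emph{Old and New Problems and Results in Combinatorial Number Theory}. L'Enseignement Math\'ematique, Geneva, 1980.

\bibitem{GS} A. Granville and K. Soundararajan. Large character sums: pretentious characters and the P\'olya--Vinogradov theorem. \emph{J. Amer. Math. Soc.}, 20:357--384, 2007.

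\bibitem{Halasz} G. Hal\'asz. On Roth's method in the theory of irregularities of point distributions. In \emph{Recent Progress in Analytic Number Theory}, vol.~2, pages 79--94. Academic Press, 1981.

\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l. Expansion, divisibility and parity. arXiv:2103.06853, 2021.

\bibitem{IK} H. Iwaniec and E. Kowalski. \emph{Analytic Number Theory}. American Mathematical Society, 2004.

\bibitem{KMPT} O. Klurman, A. P. Mangerel, C. Pohoata and J. Ter\"av\"ainen. Multiplicative functions that are close to their mean. arXiv:1911.06265, 2019.

\bibitem{KL} B. Konev and A. Lisitsa. Computer-aided proof of Erd\H{o}s discrepancy properties. arXiv:1405.3097, 2014.

\bibitem{LGS} R. Le Bras, C. P. Gomes and B. Selman. On the Erd\H{o}s discrepancy problem. arXiv:1407.2510, 2014.

\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao. An averaged form of Chowla's conjecture. \emph{Algebra Number Theory}, 9:2167--2196, 2015. Corrected version: arXiv:1503.05121.

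\bibitem{MS} J. Matou\v{s}ek and J. Spencer. Discrepancy in arithmetic progressions. \emph{J. Amer. Math. Soc.}, 9:195--204, 1996.

\bibitem{McN} R. McNamara. \emph{Dynamical Methods for the Sarnak and Chowla Conjectures}. PhD thesis, UCLA, 2021.

\bibitem{MOP} S. Mohanty, R. O'Donnell and P. Paredes. Explicit near-Ramanujan graphs of every degree. In \emph{Proceedings of STOC 2020}.

\bibitem{OpenAI} OpenAI. Ordinary two-point correlations of multiplicative functions. Preprint, github.com/openai/math, 2026.

\bibitem{Pilatte} C. Pilatte. Improved bounds for the two-point logarithmic Chowla conjecture. arXiv:2310.19357, 2023.

\bibitem{Roth} K. F. Roth. Remark concerning integer sequences. \emph{Acta Arith.}, 9:257--260, 1964.

\bibitem{Shiu} P. Shiu. A Brun--Titchmarsh theorem for multiplicative functions. \emph{J. Reine Angew. Math.}, 313:161--170, 1980.

\bibitem{Tao} T. Tao. The Erd\H{o}s discrepancy problem. \emph{Discrete Analysis}, 2016:1.

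\bibitem{TT} T. Tao and J. Ter\"av\"ainen. Quantitative correlations and some problems on prime factors of consecutive integers. arXiv:2512.01739, 2025.

\end{thebibliography}
\end{document}
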